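\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ib}{\int_{\pt}}

\begin{document}

\title[Terminal velocities in the PN model]{Universal terminal velocities of screw dislocations in the elastodynamic Peierls--Nabarro model}
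\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Peierls--Nabarro model with inertia and without friction, that is, the wave equation in a half plane coupled to a periodic misfit potential on the slip line. We prove that $N\geq2$ well separated screw dislocations of the same sign, released from rest, resolve into $N$ Lorentz contracted steady profiles and a self-similar elastic field. Their limiting velocities are subsonic and depend neither on the initial data nor on the potential. Two dislocations, for instance, each reach $\sqrt{4\sqrt2-5}$ times the shear wave speed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation and Problem.}
Crystals deform plastically through the motion of dislocations. The Peierls--Nabarro (PN) model \cite{Peierls,Nabarro} describes these defects by gluing two elastic half spaces with a periodic misfit potential. A basic question is what state the material reaches after a long time. Gao and Liu \cite{GL} answered it for one dislocation under the gradient flow, where the solution converges exponentially to a steady profile. The gradient flow presupposes strong friction and instantaneous elastic equilibrium. Here we assume neither, and we ask the question for any number of dislocations.

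Let $u(t,x,y)$ be the antiplane displacement of the upper half crystal. Write $z=x+iy\in\R^2_+$ and $\theta=\arg z$. With shear wave speed $1$, the elastodynamic PN model for screw dislocations \cite{Eshelby,Pellegrini} is
\begin{equation}\label{PN}
 u_{tt}=\Delta u\quad\text{for }y>0,\qquad u_y=f(u)\quad\text{for }y=0,
\end{equation}
where $f=F'$. We assume that
\begin{equation}\label{pot}
 F\in C^\infty(\R)\text{ is $\pi$-periodic},\qquad F(0)=0,\qquad F>0\text{ on }(0,\pi),\qquad F''(0)=1.
\end{equation}
The values of the period and of $F''(0)>0$ are normalizations. By \cite[Theorems 1.2 and 1.6]{CS} there is a bounded steady solution $\phi$, unique up to translation, with
\begin{equation}\label{layer}
 \phi_x<0,\qquad \phi(-\infty,0)=\pi,\qquad\phi(+\infty,0)=0,\qquad|\phi_x(x,0)|\leq\frac{C}{1+x^2}.
\end{equation}
We fix $\phi(0)=\pi/2$. For Frenkel's potential $F=\frac12\sin^2u$ one has $\phi=\arg(z+i)$. Lorentz transformations of $\phi$ give dislocations gliding at every speed less than $1$ \cite{Frank}, so a single dislocation has no preferred velocity.

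The profile $\phi$ has infinite energy. We therefore measure the data against the superposition $\Phi^\flat_c(z):=\sum_{j=1}^N\phi(z-c_j)$, in the space $\HH$ with norm
\[
 \|w\|_{\HH}^2:=\int_{\R^2_+}|\nabla w|^2\ud z+\int_\R w(x,0)^2\ud x.
\]
Fix $\xi_1<\dots<\xi_N$, let $L$ be large, and put $T:=L\sqrt{\log L}$. We consider data $(u,u_t)|_{t=0}=(u_0,u_1)$ that are close to $N$ dislocations at rest at the points $L\xi_j$, with the crystal in equilibrium far away:
\begin{gather}
 \|u_0-\Phi^\flat_{L\xi}\|_{\HH}+\|u_1\|_{L^2}\leq\eta;\label{in1}\\
 u_1=0\text{ and $u_0$ is a steady solution of \eqref{PN} in the region }|z|>T/2.\label{in2}
\end{gather}

\begin{rem}
Dislocations that are held in place by forces on their cores, and released at $t=0$, provide such data. Let $S\subset\R$ be the set of points at distance at least $R$ from every $L\xi_j$, and look for a harmonic $w\in\HH$ with
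\[
 w_y-w=\mathbf 1_S\big(f(\Phi^\flat_{L\xi}+w)-\pt_y\Phi^\flat_{L\xi}-w\big)\quad\text{on }y=0.
\]
For large fixed $R$ the right side maps a small ball of $\HH$ to $L^2(\R)$ with a small Lipschitz constant. It is $O(1/L)$ at $w=0$; see \eqref{Bflat}. The contraction principle gives $\|w\|_\HH\leq C/L$. Thus $(\Phi^\flat_{L\xi}+w,0)$ satisfies \eqref{in1} and \eqref{in2}, and so does any small perturbation of it supported in $|z|\leq T/2$.
\end{rem}

\subsection*{Main Results and Related References.}
On the set $\{a\in\R^N:a_1<\dots<a_N\}$ define
\begin{equation}\label{W}
 W(a):=-\sum_{j<k}\log\sinh(a_k-a_j)+2N\sum_j\log\cosh\frac{a_j}2.
\end{equation}
This function is strictly convex, blows up at the boundary, and is at least $\sum|a_j|-C$. So it has exactly one critical point $a^*$, determined by
\begin{equation}\label{astar}
 \sum_{k\neq j}\coth(a_j^*-a_k^*)=N\tanh\frac{a_j^*}2,\qquad j=1,\dots,N.
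\end{equation}
Set $v_j^*:=\tanh a_j^*$. For $\zeta=\sigma+i\vt$ with $0<\vt<\pi/2$ let
\[
 U_a(\zeta):=\sum_j\arg\sinh(\zeta-a_j)-2N\arg\cosh\frac\zeta2.
\]

\begin{thm}\label{mainth}
Assume \eqref{pot}, and let $N\geq2$ and $\xi_1<\dots<\xi_N$. There exist $\eta,L_0,\mu>0$ such that the following holds. If $L\geq L_0$ and the data satisfy \eqref{in1} and \eqref{in2}, then \eqref{PN} has a unique global solution, and there are $C^1$ curves $x_1(t)<\dots<x_N(t)$, defined for large $t$, such that:
\begin{enumerate}[(i)]
\item $|x_j'(t)-v_j^*|\leq C(\log t)^{-\mu}$;
\item as $t_0\to\infty$,
\[
 u\big(t_0+t,\,x_j(t_0)+x,\,y\big)\to\phi\bigg(\frac{x-v_j^*t}{\sqrt{1-(v_j^*)^2}},\,y\bigg)+(N-j)\pi\quad\text{in }H^1_{loc}(\R\times\overline{\R^2_+});
\]
\item as $\rho\to\infty$,
\[
 u(\rho t,\rho x,\rho y)\to U_{a^*}\Big(\operatorname{artanh}\frac xt+i\arcsin\frac y{\sqrt{t^2-x^2}}\Big)
\]
in $H^1_{loc}$ of the cone $\{t>|z|,\ y\geq0\}$ with the rays $\{z=v_j^*t\}$ removed.
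\end{enumerate}
\end{thm}

The terminal velocities depend only on $N$. Solving \eqref{astar} gives
\[
 v^*=\pm\sqrt{4\sqrt2-5}\approx\pm0.810\quad(N=2),\qquad v^*=0,\ \pm\sqrt{6\sqrt7-15}\approx\pm0.935\quad(N=3).
\]
We prove somewhat more than (ii) and (iii): the remainder tends to zero in the energy norm on entire hyperboloids; see \eqref{final}. The theorem is perturbative. It says nothing about large perturbations or about dislocations of opposite signs.

For the overdamped PN model, the passage to repelling particles is due to Gonz\'alez and Monneau \cite{GM}. The long time behavior of several dislocations was studied in \cite{PV,CDP}; there, dislocations of the same sign separate like $\sqrt t$. Models with diffusion in the bulk are treated in \cite{GR,GP}. All of these equations are dissipative and have a comparison principle.

For \eqref{PN}, Eshelby \cite{Eshelby} found formally that a dislocation has a logarithmically large mass and obeys an equation of motion with memory; see also \cite{Pellegrini}. The closest rigorous results in the literature concern vortices of Ginzburg--Landau wave equations \cite{Lin,Jerrard,GS}. They derive Newton's law for slow vortices on finite time intervals, which corresponds to the initial stage of the motion here. For long times, see \cite{LPPSS} on the asymptotic stability of a single gauged vortex, and \cite{JKL,JL} on clusters of one-dimensional kinks, whose interaction is exponentially small. In \eqref{PN} the force between dislocations decays only like $1/t$, and the work it does is unbounded.

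\subsection*{Difficulties and Methods.}
At time $t$ the masses of the dislocations, the released interaction energy and the radiated energy are all expected to be of order $\log t$. So energy conservation neither controls the radiation nor determines the velocities. We work on the hyperboloids $(t+T)^2-|z|^2=e^{2s}$, as in Klainerman's method \cite{Kl}. In these variables \eqref{PN} is a damped wave equation with cores of size $e^{-s}$, and no memory term appears. The function $W$ is its renormalized energy in the sense of \cite{BBH,Kurzke,CCK}.

The damping does not suffice by itself, because the shrinking of the cores feeds energy into the system at the same rate. An oscillation trapped at a core would not decay. We exclude such oscillations by proving that the linearized operator has no eigenvalue, using the weights of Froese and Herbst \cite{FH}. Even the translation mode $\phi_x$ is not an eigenfunction, since it is not square integrable. The RAGE theorem then shows that the remainder is small near the cores on time average. This qualitative fact is all we need to make a perturbed energy decay.

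The centers of the cores may still fluctuate rapidly. We use a localized momentum with a quadratic correction, an idea found in \cite{JKL}, and we show that the fluctuations are a total derivative up to small errors. The corrected positions then follow the gradient flow of $W$ in the time $\log\log t$.

\subsection*{Outlines}
Section \ref{sec2} derives the equations for the positions and for the perturbed energy. Section \ref{sec3} contains the spectral analysis and the decay of the remainder. In Section \ref{sec4} we follow the dislocations from rest to their terminal velocities. Two standard proofs are given in the appendices.

\section{The dynamic solution in self-similar variables}\label{sec2}

In this section we split the solution into a reference profile and a remainder, and compute how both evolve. We write $\ib$ for an integral over the slip line. Unless stated otherwise, the constants in $c$, $C$, $O(\cdot)$ and $\lesssim$ depend only on $F$, $N$ and the number $\Lambda$ introduced below.

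\subsection{Global solution and steady profile}
The next two statements are proved in Appendices \ref{appA} and \ref{appB}. Local spaces are understood up to the slip line.

\begin{prop}[Global solution]\label{wp}
Let $(u_0,u_1)\in H^1_{loc}\times L^2_{loc}$.
\begin{enumerate}[(i)]
\item Problem \eqref{PN} has a unique weak solution $u\in C(\R;H^1_{loc})\cap C^1(\R;L^2_{loc})$, and the speed of propagation is at most $1$.
\item On a smooth radial spacelike surface $t=k(z)$ the pair $(u,u_t)$ belongs to $H^1_{loc}\times L^2_{loc}$. It varies continuously along smooth families of such surfaces.
\item The identities obtained by multiplying \eqref{PN} by $Xu$ and integrating by parts hold for every compactly supported $C^1$ vector field $X$ tangent to $\{y=0\}$.
\end{enumerate}
\end{prop}

\begin{lem}[Far field of the steady profile]\label{far}
For $|z|\geq1$ and $k=0,1,2$ we have $|\nabla^k(\phi-\theta)|\lesssim|z|^{-1-k}$.
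\end{lem}

Hardy's inequality in $y$ and the embedding $H^{1/2}(\R)\subset L^p(\R)$ give
\begin{equation}\label{hardy0}
 \|w/(1+y)\|_{L^2(\R^2_+)}+\|w(\cdot,0)\|_{L^p(\R)}\lesssim\|w\|_\HH,\qquad2\leq p\leq4.
\end{equation}
In particular $C_c^\infty(\overline{\R^2_+})$ is dense in $\HH$.

\subsection{Hyperbolic coordinates and reference profile}
For $s\geq s_0:=\log T$ and $\zeta=\sigma+i\vt$ in the strip $\Omega:=\{0<\vt<\pi/2\}$, set
\begin{equation}\label{coord}
 t+T=e^s\frac{\cosh\sigma}{\cos\vt},\qquad x=e^s\frac{\sinh\sigma}{\cos\vt},\qquad y=e^s\tan\vt.
\end{equation}
Put $\eps:=e^{-s}$ and $m:=\cos^{-2}\vt$. The Minkowski metric is $e^{2s}(-\mathrm ds^2+m|\mathrm d\zeta|^2)$, so \eqref{PN} becomes
\[
 m(u_{ss}+u_s)=\Delta_\zeta u\quad\text{in }\Omega,\qquad u_\vt=\eps^{-1}f(u)\quad\text{on }\vt=0.
\]
Let $\la\cdot,\cdot\ra$ and $\|\cdot\|$ be the inner product and norm of $L^2(\Omega;m\ud\zeta)$. Other integrals over $\Omega$ are taken with respect to Lebesgue measure. Let $\mathcal X$ be the space of $\psi\in H^1(\Omega)$ vanishing on $\vt=\pi/2$, with norm $\|\psi\|_\eps^2:=\int|\nabla\psi|^2+\eps^{-1}\ib\psi^2$. Rescaling \eqref{hardy0} and using Hardy's inequality at $\vt=\pi/2$, we get
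\begin{equation}\label{hardy}
 \|\psi/(\vt+\eps)\|\lesssim\|\psi\|_\eps,\qquad\eps^{-1}\ib|\psi|^3\lesssim\|\psi\|_\eps^3.
\end{equation}
Define
\[
 \E(u):=\frac12\int|\nabla u|^2+\frac1\eps\ib F(u),\qquad\A(u)[\psi]:=\int\nabla u\cdot\nabla\psi+\frac1\eps\ib f(u)\psi.
\]
We check in Proposition \ref{entry} that our solutions have finite energy on each hyperboloid. The equation and the energy identity then read
\begin{equation}\label{eq}
 \la u_{ss}+u_s,\psi\ra+\A(u)[\psi]=0\quad(\psi\in\mathcal X),\qquad
 \Big(\frac12\|u_s\|^2+\E(u)\Big)'=-\|u_s\|^2+\frac1\eps\ib F(u),
\end{equation}
where a prime is the total derivative in $s$. There is no flux at infinity, because the metric $m|\mathrm d\zeta|^2$ is complete and we can exhaust $\Omega$ by cutoffs with gradient $O(\sqrt m)$.

Fix a smooth radial cutoff $\chi$, equal to $1$ on $|\zeta|\leq1$ and to $0$ on $|\zeta|\geq2$. Let $\lambda:=\eps^{1/4}$. We insert steady cores into $U_a$ by setting
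\[
 \Theta(\zeta):=\arg\sinh\zeta+\chi\Big(\frac\zeta\lambda\Big)(\phi-\theta)\Big(\frac\zeta\eps\Big),\qquad
 \Phi:=\sum_j\Theta(\zeta-a_j)-2N\arg\cosh\frac\zeta2.
\]
We regard $\Phi$ and its residual $R:=\A(\Phi)$ as functions of $(s,a)$; for them $\pt_s$ is taken at fixed $a$. We also use the notation
\begin{gather*}
 e_j:=\pt_{a_j}\Phi=-\Theta_\sigma(\zeta-a_j),\qquad r_j:=\eps+|\zeta-a_j|,\qquad M:=\frac{\pi s}2,\qquad A:=2|a^*|+2,\\
 g:=\Big(1+\sum_{j<k}(a_k-a_j)^{-2}\Big)^{-1/2},\qquad\chi_j:=\chi\big(8(\zeta-a_j)/g\big).
\end{gather*}
Here $M$ is the mass of a dislocation, and $g$ is comparable to the smaller of $1$ and the minimal gap. The first derivatives of $\chi_j$ in $\zeta$ and in $a$ are $O(1/g)$, and are supported where $g/8\leq|\zeta-a_j|\leq g/4$.

\begin{lem}[Properties of the reference profile]\label{ref}
Assume $|a|\leq A$, $(sg^2)^{-1}\leq\Lambda$, and $s$ is large. Then:
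\begin{enumerate}[(i)]
\item $|e_j|+r_j|\pt_\sigma e_j|\lesssim e^{-|\sigma|}\cos\vt/r_j$ and $\la e_j,e_k\ra=M\mathbf 1_{j=k}+O(\log s)$.
\item $\Phi_s$ is supported in the discs $|\zeta-a_j|\leq2\lambda$, where $|\Phi_s|+|\Phi_{ss}|+r_j|\nabla\Phi_s|\lesssim\eps/r_j$. Moreover $\pt_se_j=-\chi_j\pt_\sigma\Phi_s$ in $\Omega$, and $e_j=-\chi_j\Phi_\sigma$ on $\vt=0$.
\item $|R[\psi]|+|(\pt_sR)[\psi]|+\big|(\pt_{a_j}R)[\psi]-R[\chi_j\psi_\sigma]\big|\lesssim\eps^{1/4}\|\psi\|_\eps$ for $\psi\in\mathcal X$.
\item $R[e_j]=\pi\,\pt_{a_j}W(a)+O(\eps^{1/4})$.
\end{enumerate}
\end{lem}

\begin{proof}
Step 1. The pointwise bounds in (i) and (ii) follow from Lemma \ref{far}, from $z\cdot\nabla\theta=0$, and from $\pt_\sigma\arg\sinh\zeta=-\sin2\vt/(\cosh2\sigma-\cos2\vt)$. Up to $O(1)$, the quantity $\|e_j\|^2$ is the integral of $\theta_x^2=\sin^2\theta/|z|^2$ over the half annulus $\eps<|z|<1$, which is $M$. For $j\neq k$ the pointwise bounds give $|\la e_j,e_k\ra|\lesssim1+\log(1/g)$. The two identities in (ii) hold because $2\lambda<g/8$ and $U_a$ is piecewise constant on $\vt=0$.

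Step 2. Integrating by parts, we have
\[
 R[\psi]=-\sum_j\int\Delta\Theta(\zeta-a_j)\,\psi+\ib B\psi,\qquad B=\sum_jB_0(\sigma-a_j)+N\tanh\frac\sigma2,
\]
where $B_0:=\eps^{-1}f(\Theta)-\Theta_\vt$ on $\vt=0$. The densities are smooth, so $R[\chi_j\psi_\sigma]$ makes sense. Since $\phi$ is a steady solution,
\[
 B_0=\sigma^{-1}-\coth\sigma\quad\text{for }|\sigma|\leq\lambda,\qquad B_0=-\coth\sigma\quad\text{for }|\sigma|\geq2\lambda.
\]
In between, $B_0$ and $\pt_sB_0$ are $O(1/\lambda)$ by Lemma \ref{far}. The functions $\Delta\Theta$ and $\pt_s\Delta\Theta$ are $O(\eps/\lambda^3)$ and are supported in $\lambda\leq|\zeta|\leq2\lambda$. At infinity $B=O(e^{-|\sigma|})$. By \eqref{hardy}, the first two terms in (iii) are therefore at most $C(\sqrt{\eps/\lambda}+\eps/\lambda)\|\psi\|_\eps$. In the third term the bulk integrals cancel. What remains is $\ib(\pt_{a_j}B+\pt_\sigma(\chi_jB))\psi$, and the bracket is $O(g^{-2}e^{-|\sigma|})$ because $B_0'(\sigma-a_j)$ cancels where $\chi_j=1$. This proves (iii).

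Step 3. On $\vt=0$ the function $e_j$ is supported in $|\sigma-a_j|\leq2\lambda$, is $O(\eps/r_j^2)$, and has integral $\pi$. The bulk integrals and the term $B_0(\sigma-a_j)$ contribute $O(\eps/\lambda^2)$ to $R[e_j]$. On the support of $e_j$ the rest of $B$ equals $\pt_{a_j}W+O(|\sigma-a_j|/g^2)$. This proves (iv).
\end{proof}

\subsection{Equations of motion}
Fix $Z\in C_c^\infty(\R^2_+)$ with $\int Z\phi_x=-1$, and let $Z_j:=\eps^{-1}Z((\zeta-a_j)/\eps)$. We decompose
\begin{equation}\label{dec}
 u=\Phi(s,a(s))+w,\qquad w\in\mathcal X,\qquad\int wZ_j=0\quad(j=1,\dots,N).
\end{equation}
The Jacobian of $(\int(u-\Phi)Z_j)_j$ with respect to $a$ is $-I+O(\|u-\Phi\|_\eps+\eps/g)$, and $\|e_j\|_\eps\lesssim1/\eps$. So if $\|u-\Phi\|_\eps$ is small, the implicit function theorem yields \eqref{dec} after a change of $a$ of size $O(\eps)$, which increases $\|u-\Phi\|_\eps$ at most by a constant factor. The decomposition continues, with $a\in C^1$, as long as the bounds in Definition \ref{adm} below hold.

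Define the momenta, the mean velocities and the fluctuations by
\[
 p_j:=\la u_s,\,e_j-\chi_jw_\sigma\ra,\qquad q:=p/M,\qquad b:=a'-q,
\]
and let $v:=u_s-\sum_jq_je_j$ and $\ell_j:=\la w,e_j\ra$. We measure sizes by
\[
 \delta^2:=\|w\|_\eps^2+\|v\|^2,\qquad\nu^2:=|b|^2+\sum_j\ib\frac{w^2}{r_j},\qquad\kappa:=s|q|^2+\frac1{sg^2},\qquad\omega:=\frac{\log s}{\sqrt s}.
\]
Thus $\delta$ is the size of the whole remainder and $\nu$ is the size of its part near the cores. Note that $|q|\leq\sqrt{\kappa/s}$, $1/g\leq\sqrt{\kappa s}$ and $\kappa\geq1/s$.

\begin{defn}\label{adm}
The solution is \emph{$\Lambda$-admissible} on an interval if \eqref{dec} holds there with $|a|\leq A$, $\kappa\leq\Lambda$, $\delta\leq\delta_*(\Lambda)$ and $s\geq s_*(\Lambda)$. Here $\delta_*$ is a sufficiently small constant and $s_*$ is a sufficiently large one.
\end{defn}

We shall use the Taylor remainders and the bilinear form
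\begin{gather*}
 F_2:=F(\Phi+w)-F(\Phi)-f(\Phi)w,\qquad f_2:=f(\Phi+w)-f(\Phi)-f'(\Phi)w,\\
 Q(w,\psi):=\int\nabla w\cdot\nabla\psi+\frac1\eps\ib f'(\Phi)w\psi.
\end{gather*}
By definition $\A(u)[\psi]=R[\psi]+Q(w,\psi)+\eps^{-1}\ib f_2\psi$. Differentiating $R$ gives
\begin{equation}\label{dR}
 Q(w,e_j)=(\pt_{a_j}R)[w],\qquad Q(w,\Phi_s)=(\pt_sR)[w]-\frac1\eps\ib f(\Phi)w.
\end{equation}

\begin{prop}[Equations of motion]\label{motion}
For a $\Lambda$-admissible solution we have $|\ell|\lesssim\delta$ and
\begin{gather}
 b_j=\int vZ_j+O(\delta^2+\omega^2),\label{b}\\
 \la u_s,e_j\ra=p_j+O(\delta),\qquad\|u_s\|^2=M|q|^2+\|v\|^2+O(\omega\delta+\omega^2),\label{kin}\\
 Mb+\ell'=O(\omega+\delta\log s+\sqrt s\,\delta^2),\label{ell}\\
 p'+p=-\pi\nabla W(a)+O\big((\delta^2+s^{-1})/g\big).\label{p}
\end{gather}
\end{prop}

\begin{proof}
Step 1. We have
\begin{equation}\label{ws}
 w_s=u_s-\sum_ka_k'e_k-\Phi_s=v-\sum_kb_ke_k-\Phi_s.
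\end{equation}
Differentiate $\int wZ_j=0$. By \eqref{hardy}, the integral of $|w|$ over the support of $Z_j$ is $O(\eps^2\delta)$. Hence $b_j=\int vZ_j+O((|q|+|b|)\delta+\sqrt\eps(1+|b|))$. As $\delta$ is small, \eqref{b} follows. In particular
\[
 \nu\lesssim\delta+\omega^2,\qquad|a'|\lesssim\nu+s^{-1/2}\lesssim\delta+s^{-1/2}.
\]

Step 2. Since $\|u_s\|\lesssim1$, the definition of $p_j$ gives the first formula in \eqref{kin}. By Lemma \ref{ref}(i), it implies $\la v,e_j\ra=O(\delta+\omega)$, and the second formula follows. Lemma \ref{ref} and \eqref{hardy} give $|\ell|\lesssim\delta$ and $|\la w,\pt_\sigma e_j\ra|\lesssim\sqrt s\,\delta$. By \eqref{ws},
\[
 \ell_j'=\la v,e_j\ra-\sum_kb_k\la e_k,e_j\ra-a_j'\la w,\pt_\sigma e_j\ra+O(\eps s).
\]
This proves \eqref{ell}.

Step 3. Let $\psi_j:=e_j-\chi_jw_\sigma$. It differs from $-\chi_ju_\sigma$ by a regular function, so Proposition \ref{wp}(iii) justifies the following computation. By \eqref{eq},
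\[
 p_j'+p_j=\la u_s,\psi_j'\ra-\A(u)[\psi_j].
\]
By \eqref{ws} and Lemma \ref{ref}(ii),
\[
 \psi_j'=\sum_ka_k'(\chi_j-\mathbf 1_{j=k})\pt_\sigma e_k-\chi_j'w_\sigma-\chi_j\pt_\sigma u_s.
\]
The coefficient of $a_k'$ is $O(e^{-|\sigma|}\cos\vt/(g+r_j)^2)$. Its norm and its inner product with each $e_l$ are thus $O(1/g)$. Next, $-\la u_s,\chi_j\pt_\sigma u_s\ra=\frac12\la u_s,u_s\pt_\sigma\chi_j\ra$, and the norm of $u_s$ on the annulus $g/8\leq|\zeta-a_j|\leq g/4$ is $O(\delta+|q|)$. Hence
\[
 |\la u_s,\psi_j'\ra|\lesssim(\delta+|q|+|a'|)^2/g\lesssim(\delta^2+s^{-1})/g.
\]
For the other term we use \eqref{dR} and $\pt_\sigma F_2=(f(u)-f(\Phi))w_\sigma+f_2\Phi_\sigma$ to obtain
\begin{align*}
 \A(u)[\psi_j]={}&R[e_j]+(\pt_{a_j}R)[w]-R[\chi_jw_\sigma]+\int\Big(\frac12|\nabla w|^2\pt_\sigma\chi_j-w_\sigma\nabla w\cdot\nabla\chi_j\Big)\\
 &+\frac1\eps\ib\Big(f_2\,(e_j+\chi_j\Phi_\sigma)+F_2\,\pt_\sigma\chi_j\Big).
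\end{align*}
By Lemma \ref{ref}(ii)--(iv) this is $\pi\pt_{a_j}W+O(\eps^{1/4}+\delta^2/g)$, which proves \eqref{p}.
\end{proof}

\subsection{Perturbed energy}
The next proposition shows that the remainder is damped, except for an error which is located at the cores and measured by $\nu$.

\begin{prop}[Perturbed energy identity]\label{energy}
For a $\Lambda$-admissible solution there is a locally Lipschitz function $\G(s)$ such that
\begin{align}
 \G&=\tfrac18\|v\|^2+\tfrac38\|v+w\|^2+\tfrac12Q(w,w)+O(\delta^3+\omega\delta+\omega^2),\label{G}\\
 \G'&=-\tfrac14\big(\|v\|^2+Q(w,w)\big)-\tfrac12\int|\nabla w|^2+\Err,\label{dG}
\end{align}
where $\Err$ denotes a term of size $O\big((\omega+\nu)(\omega+\delta)+(\sqrt\kappa+\delta)\delta^2\big)$.
\end{prop}

\begin{proof}
Step 1. Let
\[
 \G_1:=\frac12\|u_s\|^2+\E(u)-\E(\Phi)-\frac{|p|^2}{2M}-\la u_s,\Phi_s\ra.
\]
Since $\|\Phi_s\|_\eps\lesssim1$, Lemma \ref{ref} gives
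\[
 \E(\Phi)'=\frac1\eps\ib F(\Phi)+\pi a'\cdot\nabla W+O(\eps^{1/4}).
\]
From \eqref{p} and $|q|/g\leq\kappa$ we get
\[
 \Big(\frac{|p|^2}{2M}\Big)'=q\cdot p'-\frac\pi4|q|^2=-M|q|^2-\pi q\cdot\nabla W+\Err.
\]
By \eqref{eq}, \eqref{dR} and $\|\Phi_s\|+\|\Phi_{ss}\|\lesssim\eps\sqrt s$,
\[
 \la u_s,\Phi_s\ra'=\frac1\eps\ib f(\Phi)w-\frac1\eps\ib f_2\Phi_s+\sum_ja_j'\la u_s,\pt_se_j\ra+O(\eps^{1/4}).
\]
The second term on the right is $O(\nu^2)$. The third is $O(|a'|(\delta+|q|))$, since $|\pt_se_j|\lesssim\eps/r_j^2$. Both are of the form $\Err$. Combining these formulas with \eqref{eq} and \eqref{kin}, we find
\begin{equation}\label{G1}
 \G_1'=-\|v\|^2+\frac1\eps\ib F_2-\pi b\cdot\nabla W+\Err.
\end{equation}

Step 2. Let $\G_2:=\la w,u_s\ra+\frac12\|w\|^2$. By \eqref{eq} and \eqref{ws},
\[
 \G_2'=\|u_s\|^2-\sum_ja_j'\big(\la u_s,e_j\ra+\ell_j\big)-\la u_s+w,\Phi_s\ra-\A(u)[w].
\]
Using \eqref{kin}, \eqref{hardy} and $a'=q+b$, we obtain
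\begin{equation}\label{G2}
 \G_2'=\|v\|^2-Q(w,w)-b\cdot p+\Err.
\end{equation}

Step 3. It remains to remove the terms linear in $b$. Let $\Xi:=(\pi\nabla W+\frac34p)/M$. Then $|\Xi|\lesssim\sqrt{\kappa/s}$. Since $|\nabla^2W|\lesssim g^{-2}\lesssim s$ and $|p'|\lesssim\sqrt s$, we also have $|\Xi'|\lesssim\omega+\nu$. So \eqref{ell} gives
\[
 M\,\Xi\cdot b+(\Xi\cdot\ell)'=\Err.
\]
Set $\G:=\G_1+\frac34\G_2-\Xi\cdot\ell$. By \eqref{hardy},
\[
 \frac12\int|\nabla w|^2+\frac1\eps\ib F_2=\frac12Q(w,w)+O(\delta^3).
\]
Together with \eqref{G1} and \eqref{G2}, this gives \eqref{dG}. The left side of the last formula equals $\E(u)-\E(\Phi)-R[w]$. Hence, up to the error allowed in \eqref{G}, $\G$ equals $\frac12\|v\|^2+\frac12Q(w,w)+\frac34\la w,v\ra+\frac38\|w\|^2$. This is \eqref{G}.
\end{proof}

\section{Spectral analysis for the linearized operator and decay of the remainder}\label{sec3}

In this section we show that $\G$ controls $\delta^2$ and that $\nu$ is small on time average. These two facts give the decay in Theorem \ref{decay}. Let $V(x):=f'(\phi(x,0))$ and
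\[
 Q_0(w,\psi):=\int_{\R^2_+}\nabla w\cdot\nabla\psi+\ib Vw\psi.
\]
By \eqref{layer}, $|V-1|+|xV'|\lesssim(1+|x|)^{-1}$. Let $H$ be the self-adjoint operator on $L^2(\R^2_+)$ with form $Q_0$ and form domain $H^1$. It acts as $-\Delta$ with the boundary condition $w_y=Vw$.

The function $\phi_x$ is negative, harmonic, and satisfies this boundary condition. By Lemma \ref{far} it lies in $\HH$ but not in $L^2$. For $w\in C_c^\infty(\overline{\R^2_+})$, integration by parts gives $Q_0(w,w)=\int\phi_x^2|\nabla(w/\phi_x)|^2$. By density and Fatou's lemma,
\begin{equation}\label{ker}
 Q_0(w,w)\geq0\text{ on }\HH,\text{ with equality exactly when }w\in\R\phi_x.
\end{equation}

\begin{prop}[Coercivity]\label{coer}
There is $\gamma>0$ with the following property. Suppose that $|c_j-c_k|\geq1/\gamma$ for $j\neq k$, and that $|\widetilde V-1-\sum_j(V(\cdot-c_j)-1)|\leq\gamma$ on $\R$. If $w\in\HH$ and $\int wZ(\cdot-c_j)=0$ for all $j$, then
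\[
 \int|\nabla w|^2+\ib\widetilde Vw^2\geq\gamma\|w\|_\HH^2.
\]
\end{prop}

\begin{proof}
Otherwise take counterexamples $w_n$ of norm $1$ with $\gamma=1/n$. Along a subsequence, the translates of $w_n$ centered at the $j$th point converge weakly to some $w^j\in\HH$. We have $\int w^jZ=0$ and $\sum\|w^j\|_\HH^2\leq1$. Traces converge locally in $L^2$, and $V-1$ vanishes at infinity. So the left side converges to
\[
 1+\sum_j\ib(V-1)(w^j)^2=\Big(1-\sum_j\|w^j\|_\HH^2\Big)+\sum_jQ_0(w^j,w^j).
\]
This limit is at most $0$, so every term on the right vanishes. By \eqref{ker} all $w^j$ are zero, which contradicts $\sum\|w^j\|^2_\HH=1$.
\end{proof}

\begin{prop}\label{noev}
The operator $H$ has no eigenvalue.
\end{prop}

\begin{proof}
By \eqref{ker} an eigenvalue must be positive. Let $H\psi=k^2\psi$ with $k>0$ and $\psi$ real.

Step 1. We prove that $\psi$ decays exponentially. Let $\varrho:=(1+|z|^2)^{1/2}$ and $\Gamma:=\gamma\varrho/(1+\varrho/n)$, where $0<\gamma\leq1\leq n$. Then $\nabla\Gamma=\beta z$ with $\beta\geq0$, and uniformly in $n$
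\[
 |(z\cdot\nabla)^2\beta|+\big|z\cdot\nabla|\nabla\Gamma|^2\big|\lesssim\gamma.
\]
The function $\Psi:=e^\Gamma\psi\in H^1$ satisfies $\Psi_y=V\Psi$ on $y=0$. With $D\Psi:=z\cdot\nabla\Psi+\Psi$, it solves
\[
 -\Delta\Psi+2\beta D\Psi+(z\cdot\nabla\beta)\Psi=(k^2+|\nabla\Gamma|^2)\Psi.
\]
Testing with $\Psi$ gives $Q_0(\Psi,\Psi)\geq k^2\int\Psi^2$. Now test with $\chi(z/r)D\Psi$, drop the nonnegative term containing $\beta(D\Psi)^2$, and let $r\to\infty$. This gives
\[
 \int|\nabla\Psi|^2+\frac12\ib(V-xV')\Psi^2\leq\frac12\int\big((z\cdot\nabla)^2\beta-z\cdot\nabla|\nabla\Gamma|^2\big)\Psi^2\leq C\gamma\int\Psi^2.
\]
For small $\gamma$ the two inequalities imply
\[
 \int|\nabla\Psi|^2+\frac{k^2}2\int\Psi^2\leq\ib xV'\Psi^2.
\]
Since $xV'\to0$, the trace inequality absorbs the part of the right side outside a large interval. The rest is bounded independently of $n$. Letting $n\to\infty$ we get $e^{\gamma\varrho}\psi\in L^2$.

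Step 2. By Step 1, the Fourier transform $\hat\psi(\varsigma,y)$ in $x$ is real analytic in $\varsigma$ for almost every $y$. It solves $\hat\psi_{yy}+(k^2-\varsigma^2)\hat\psi=0$. For $|\varsigma|<k$ this equation has no nonzero solution in $L^2(0,\infty)$. So $\hat\psi$ vanishes for $|\varsigma|<k$, and hence everywhere.
\end{proof}

\begin{lem}[Linear local decay]\label{rage}
Let $w\in L^\infty(0,t_1;\HH)$ and $v\in L^\infty(0,t_1;L^2)$, and put $\beta:=\int vZ$. Assume that $\int wZ=0$ and that, in the sense of distributions,
\begin{equation}\label{lin}
 w_t=v+\beta\phi_x,\qquad\frac{\mathrm d}{\mathrm dt}\int v\psi=-Q_0(w,\psi)\quad\text{for all }\psi\in C_c^\infty(\overline{\R^2_+}).
\end{equation}
Then
\[
 \frac1{t_1}\int_0^{t_1}\Big(\beta^2+\ib\frac{w^2}{1+|x|}\Big)\ud t\leq o(1)\,\sup_t\big(\|w\|_\HH^2+\|v\|_{L^2}^2\big)\quad\text{as }t_1\to\infty,
\]
where $o(1)$ does not depend on $(w,v)$.
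\end{lem}

\begin{proof}
Since $H^1$ is dense in $\HH$, the operator $H^{1/2}$ extends to a bounded map $J:\HH\to L^2$ with $\int JwJ\psi=Q_0(w,\psi)$. In particular $J\phi_x=0$. On the subspace $\{\int wZ=0\}$ the map $J$ is bounded below, by Proposition \ref{coer} with one center. Its range there contains that of $H^{1/2}$, which is dense because $0$ is not an eigenvalue. So $J$ is an isomorphism from this subspace onto $L^2$.

Let $\Psi:=Jw+iv$. By the first equation in \eqref{lin}, time integrals of $v$ lie in $\HH\cap L^2=H^1$, and $Jw(t')-Jw(t)=H^{1/2}\int_t^{t'}v$. The second equation extends to all $\psi\in H^1$. Hence $\Psi_t=-iH^{1/2}\Psi$ weakly, that is, $\Psi(t)=e^{-itH^{1/2}}\Psi(0)$. The integrand in the lemma is at most $\|K\Psi\|^2$, where
\[
 K\Psi:=\Big(\int\Psi Z,\ (1+|x|)^{-1/2}(J^{-1}\Psi)(\cdot,0)\Big)\in\mathbb C\times L^2(\R)
\]
is a compact operator. The RAGE theorem \cite[Section 5.4]{CFKS} states that if $K$ is compact and $S$ is self-adjoint without eigenvalues, then $t_1^{-1}\int_0^{t_1}e^{itS}K^*Ke^{-itS}\ud t\to0$ in operator norm. By Proposition \ref{noev} it applies to $S=H^{1/2}$.
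\end{proof}

\begin{lem}[Nonlinear local decay]\label{loc}
For each $\gamma>0$ there are $t_1,\gamma'>0$ with the following property. If the solution is $1$-admissible on $I=[\bar s,\bar s+t_1e^{-\bar s}]$, with $\bar s\geq1/\gamma'$ and $\delta\leq\gamma'$, then
\[
 \int_I\nu^2\ud s\leq\gamma|I|\sup_I(\delta^2+\omega^2).
\]
\end{lem}

\begin{proof}
Fix $t_1$ and suppose that no $\gamma'$ works. We obtain solutions violating the inequality on intervals $I_n$, with $\bar s_n\to\infty$ and $\alpha_n^2:=\sup_{I_n}(\delta^2+\omega^2)\to0$. Put $\eps_n:=e^{-\bar s_n}$. Since $\alpha_n\geq\omega(\bar s_n)$, every positive power of $\eps_n$ is $o(\alpha_n)$. Fix $j$, use the variables $t=(s-\bar s_n)/\eps_n$ and $z=(\zeta-a_j(\bar s_n))/\eps_n$, and set
\[
 w_n:=w/\alpha_n,\qquad v_n:=\eps_nv/\alpha_n,\qquad\beta_n:=b_j/\alpha_n.
\]
After extension by zero, these are bounded in $\HH$, $L^2$ and $\R$ for $t\in[0,t_1]$. For large $n$ the bound does not depend on $t_1$. Since $a'\to0$, we have locally uniformly $m\to1$, $\Phi\to\phi+(N-j)\pi$, and $\eps_ne_k\to-\mathbf 1_{j=k}\phi_x$. So \eqref{ws} gives $\pt_tw_n=v_n+\beta_n\phi_x+o(1)$ on compact sets.

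Let $\psi\in C_c^\infty(\overline{\R^2_+})$ be a fixed function of $z$. By \eqref{eq},
\[
 \la v,\psi\ra'=-\A(u)[\psi]-\la u_s,\psi\ra-\sum_k\big(q_k\la e_k,\psi\ra\big)'.
\]
By Lemma \ref{ref} and $|q'|\lesssim1$, the last two terms are $O(\eps+|q||a'|)=O(\alpha_n^2)$. Also $\A(u)[\psi]=Q(w,\psi)+O(\alpha_n^2)$. Dividing by $\alpha_n$, we get
\[
 \frac{\mathrm d}{\mathrm dt}\int mv_n\psi\ud z=-Q_0(w_n,\psi)+o(1).
\]
These equations give equicontinuity in $t$. Along a subsequence, $(w_n,v_n)$ converges weakly, the traces of $w_n$ converge in $C([0,t_1];L^2_{loc})$, and $\int v_nZ$ converges uniformly. By \eqref{b}, $\beta_n=\int v_nZ+o(1)$. The limit therefore satisfies the assumptions of Lemma \ref{rage}. Moreover $\alpha_n^{-2}(b_j^2+\ib w^2/r_j)$ converges uniformly to the integrand in that lemma, because the weight $(1+|x|)^{-1}$ controls the tails. Summing over $j$, we reach a contradiction if $t_1$ is large.
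\end{proof}

\begin{thm}[Decay of the remainder]\label{decay}
Let the solution be $\Lambda$-admissible on $[s_1,s_2]$.
\begin{enumerate}[(i)]
\item On this interval $\delta(s)\lesssim e^{C(s-s_1)}(\delta(s_1)+\omega(s_1))$.
\item There is $\gamma_1\in(0,1)$, depending only on $F$ and $N$, such that if $\kappa,\delta,1/s\leq\gamma_1$ on $[s_1,s_2]$, then
\[
 \delta(s)\lesssim e^{-c(s-s_1)}\delta(s_1)+\omega(s),
\]
with constants depending only on $F$ and $N$.
\end{enumerate}
\end{thm}

\begin{proof}
Rescale $w$ by $\eps$ and extend it by zero. Proposition \ref{coer} then gives $Q(w,w)\geq c\|w\|_\eps^2$. By \eqref{G}, for a large constant $C_0$ the function $\widetilde\G:=\G+C_0\omega^2$ is comparable to $\delta^2+\omega^2$. By \eqref{dG} we have $|\widetilde\G'|\lesssim\widetilde\G$, which proves (i).

For (ii) we may take $\Lambda=1$. If $\gamma_1$ is small, \eqref{dG} and Young's inequality give
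\[
 \widetilde\G'\leq-c\,\widetilde\G+C(\nu^2+\omega^2).
\]
On an interval $I$ as in Lemma \ref{loc}, all values of $\widetilde\G$ are comparable, since $|\widetilde\G'|\lesssim\widetilde\G$ and $|I|\leq1$. Choose $\gamma$ small in that lemma, and then decrease $\gamma_1$. We obtain
\[
 \widetilde\G(\bar s+|I|)\leq(1-c|I|)\,\widetilde\G(\bar s)+C|I|\,\omega(\bar s)^2.
\]
Iterate over consecutive intervals, and use (i) on the last, incomplete one. Since $\omega'/\omega\to0$, this gives $\widetilde\G(s)\lesssim e^{-c(s-s_1)}\delta(s_1)^2+\omega(s)^2$.
\end{proof}

\section{Convergence to terminal velocities}\label{sec4}

We now follow the solution through three stages. First we carry the data to the hyperboloid $s=s_0$. Then we use Newton's law on a bounded interval of $s$, until $\kappa$ is small. From there on, Theorem \ref{decay}(ii) applies for all time.

\subsection{From the initial data to the first hyperboloid}

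\begin{prop}\label{entry}
Assume \eqref{in1} and \eqref{in2}, with $\eta$ small and $L$ large. For fixed $a$, the pair $(u-\Phi,u_s)$ is continuous on $[s_0,\infty)$ with values in $\mathcal X\times L^2(m\ud\zeta)$. At $s=s_0$ the decomposition \eqref{dec} holds, and
\[
 \delta+|\sqrt{s_0}\,a-\xi|+|\sqrt{s_0}\,q+\xi|\leq C(\xi)\,\eta+o(1)\quad\text{as }L\to\infty.
\]
\end{prop}

\begin{proof}
In this proof constants may depend on $\xi$, and $\eta'$ denotes a quantity of the form $C\eta+o(1)$. The hyperboloid $s=s_0$ is the graph $t=h(z):=\sqrt{T^2+|z|^2}-T$. By \eqref{in2} we have $u=u_0$ for $|z|>t+T/2$, and in particular on the set $\{|z|\geq T,\ 0\leq t\leq h\}$.

Step 1. Energy estimate. Let $|c-L\xi|\leq c_0L$ with $c_0$ small, and put $B_c:=f(\Phi_c^\flat)-\pt_y\Phi^\flat_c$ on $y=0$. We have $|f(\alpha+\beta)-f(\alpha)-f(\beta)|\lesssim\operatorname{dist}(\alpha,\pi\mathbb Z)\operatorname{dist}(\beta,\pi\mathbb Z)$. So if $c_j$ is the center nearest to $x$,
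\begin{equation}\label{Bflat}
 |B_c(x)|\lesssim(1+|x-c_j|)^{-1}(L+|x-c_j|)^{-1}.
\end{equation}
Let $\E^\flat(u)$ be the static energy in the $z$ plane relative to $\Phi^\flat_{L\xi}$. For $w\in\HH$,
\[
 \E^\flat(\Phi_c^\flat+w)=\E^\flat(\Phi^\flat_c)+\ib B_cw+\frac12\int|\nabla w|^2+\frac12\ib f'(\Phi^\flat_c)w^2+O(\|w\|_\HH^3).
\]
In particular $\pt_{c_j}\E^\flat(\Phi^\flat_c)=-\ib B_c\phi_x(\cdot-c_j)=O(1/L)$.

Choose a smooth, radial, compactly supported $k$ with $0\leq k\leq h$, $|\nabla k|\leq3/4$, and $k=h$ for $|z|\leq T$. For $\alpha\in[0,1]$ let $u^\alpha(z)$ and $\dot u^\alpha(z)$ be the values of $u$ and $u_t$ at $t=\alpha k(z)$. For $\alpha=1$ they coincide with the values on the hyperboloid. Conservation of energy reads
\[
 \E^\flat(u^\alpha)+\frac12\int(1-\alpha^2|\nabla k|^2)(\dot u^\alpha)^2=\E^\flat(u_0)+\frac12\int u_1^2\lesssim\eta^2+L^{-2}.
\]
As in \eqref{dec}, write $u^\alpha=\Phi^\flat_{c(\alpha)}+w^\alpha$ with $\int w^\alpha Z(\cdot-c_j(\alpha))=0$. At $\alpha=0$ we have $|c-L\xi|+\|w^0\|_\HH\lesssim\eta$. Note that $\pt_\alpha u^\alpha=k\dot u^\alpha$, and that $k\lesssim L^2/T$ near the centers. So as long as $\|w^\alpha\|_\HH+\|\dot u^\alpha\|_{L^2}$ stays below a small constant, differentiating the orthogonality conditions gives $|\pt_\alpha c|\lesssim L^2/T=o(L)$. Then $\E^\flat(\Phi^\flat_c)=o(1)$, and Proposition \ref{coer} gives $\|w^\alpha\|_\HH+\|\dot u^\alpha\|_{L^2}\leq\eta'$. By continuity this persists up to $\alpha=1$. From now on $c:=c(1)=L\xi+o(L)$.

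Step 2. Weighted estimate at infinity. In $|z|>T/2$ the function $w_0:=u_0-\Phi^\flat_{L\xi}$ is harmonic, and on the slip line it satisfies
\[
 w_0\,\pt_yw_0\geq\tfrac12w_0^2-C|w_0|^3-Cx^{-4}.
\]
Let $\Gamma:=(1-\chi(2z/T))(\min\{|z|,n\}/T)^{1/2}$ and $\psi:=\Gamma w_0$. Testing the equation with $\Gamma^2w_0$ gives
\[
 \int|\nabla\psi|^2+\frac12\ib\psi^2\leq\int|\nabla\Gamma|^2w_0^2+C\ib|w_0|\psi^2+o(1)\leq\frac14\int\frac{\psi^2}{|z|^2}+C\eta\|\psi\|_\HH^2+\eta'^2,
\]
where we used \eqref{hardy0}. The first Dirichlet eigenvalue of $(0,\pi)$ is $1$. Applying this on half circles, we get $\int\psi^2/|z|^2\leq2\int|\nabla\psi|^2+CT^{-1}\ib\psi^2$. Absorbing and letting $n\to\infty$, we find
\[
 \int_{|z|>T}\frac{|z|}T\Big(|\nabla w_0|^2+\frac{w_0^2}{|z|^2}\Big)\leq\eta'^2.
\]
For fixed $\rho>0$ and large $L$, Lemma \ref{far} gives
\begin{equation}\label{tail}
 |\nabla^l(\phi(z-c_j)-\theta)|\lesssim L|z|^{-1-l}\quad\text{for }|z|\geq\rho T,\ l=0,1,
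\end{equation}
and the same holds with $L\xi_j$ in place of $c_j$. Hence $\int(1+h/T)|\nabla w^1|^2\ud z\leq\eta'^2$.

Step 3. Change of variables. On $s=s_0$ the coordinates \eqref{coord} satisfy
\[
 \int|\nabla_\zeta\psi|^2\ud\zeta\leq\int\Big(1+\frac hT\Big)|\nabla_z\psi|^2\ud z,\qquad m\ud\zeta=\frac{\ud z}{T(T+h)},\qquad\frac{\ud\sigma}\eps\leq\ud x\ \text{ on }\vt=0.
\]
Thus $w^1\in\mathcal X$ and $\|w^1\|_\eps\leq\eta'$. On every hyperboloid we have
\begin{equation}\label{theta}
 \theta=\arg(\sinh\sigma+i\sin\vt)=\arg\sinh\zeta-2\arg\cosh\frac\zeta2.
\end{equation}
Outside a compact set, which is locally uniform in $s$, we have $u=u_0$ and $u_s=z\cdot\nabla u_0$. So Step 2, \eqref{theta} and Proposition \ref{wp}(ii) give the continuity statement.

Put $a_j:=\operatorname{arsinh}(c_j/T)$, so that $\sqrt{s_0}\,a=\xi+o(1)$. We claim that $\|\Phi^\flat_c-\Phi\|_\eps=o(1)$. Near $\zeta=0$ the Jacobian matrix of $\zeta\mapsto z$ is $T(I+O(|\zeta|^2))$. By Lemma \ref{far}, in a small fixed neighborhood of $\zeta=0$,
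\begin{equation}\label{near}
 \big|\nabla_\zeta\big(\phi(z-c_j)-\Theta(\zeta-a_j)\big)\big|+|T\phi_x(z-c_j)+e_j|\lesssim r_j+\frac1{s_0r_j}.
\end{equation}
So for small $\rho$, the Dirichlet integral of $\Phi^\flat_c-\Phi$ over $|\zeta|\leq\rho$ is $O(\rho^4)+o(1)$. Over $|\zeta|\geq\rho$ it is $o(1)$, by \eqref{tail}, \eqref{theta} and $a\to0$. On the slip line, consider $\phi(z-c_j)-\Theta(\zeta-a_j)$ as a function of $x-c_j$. It tends to $0$ pointwise and is $O((1+|x-c_j|)^{-1})$, so it tends to $0$ in $L^2$. Letting $\rho\to0$ proves the claim. Hence $\|u-\Phi\|_\eps\leq\eta'$. After changing $a$ by $O(\eps)$, we obtain \eqref{dec} with $\|w\|_\eps\leq\eta'$. This changes $e_j$ by $O(1)$ in the norm $\|\cdot\|$.

Step 4. Velocities. Since $\pt_s=(t+T)\pt_t+z\cdot\nabla$, on the hyperboloid we have
\[
 u_s=\frac{T^2}{T+h}\,\dot u^1+z\cdot\nabla w^1+\sum_j(z-c_j)\cdot\nabla\phi(z-c_j)+\sum_jc_j\phi_x(z-c_j).
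\]
The first three terms have norm at most $\eta'$, by Steps 1 and 2 and Lemma \ref{far}. By \eqref{near} and the bounds away from $\zeta=0$, we have $\|T\phi_x(z-c_j)+e_j\|\lesssim1$. Therefore $\|u_s+\sum_j(c_j/T)e_j\|\leq\eta'$. Lemma \ref{ref}(i) now gives $p=-Mc/T+O(\sqrt{s_0}\,\eta')$. Hence $|\sqrt{s_0}\,q+\xi|+\|v\|\leq\eta'$.
\end{proof}

\subsection{Initial acceleration}
For $\tau=s-s_0$ in a bounded interval, $\sqrt{s_0}\,a$ will be close to the solution of
\begin{equation}\label{ode}
 Y''+Y'=-2\nabla W_0(Y),\quad Y(0)=\xi,\quad Y'(0)=-\xi,\qquad W_0(Y):=-\sum_{j<k}\log(Y_k-Y_j).
\end{equation}

\begin{lem}\label{odelem}
The solution of \eqref{ode} exists without collisions for all $\tau\geq0$. The quantity $\kappa_0:=|Y'|^2+\sum_{j<k}(Y_k-Y_j)^{-2}$ satisfies $\liminf_{\tau\to\infty}\kappa_0=0$.
\end{lem}

\begin{proof}
The sum $\frac12|Y'|^2+2W_0(Y)+\int_0^\tau|Y'|^2$ is constant, so $|Y'|^2+\int_0^\tau|Y'|^2\leq C\log(2+|Y|)$. By the Cauchy--Schwarz inequality, $|Y|\leq|\xi|+(C\tau\log(2+|Y|))^{1/2}$. Thus $|Y|$, $|Y'|$ and $\int_0^\tau|Y'|^2$ are locally bounded and are $o(\tau)$ at infinity. Since $W_0(Y)$ is bounded above, no collision occurs. For $S_k:=\sum_{j>k}Y_j$ with $1\leq k<N$ we have
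\[
 S_k''+S_k'=\sum_{i\leq k<j}\frac2{Y_j-Y_i}\geq\frac2{Y_{k+1}-Y_k}.
\]
Integrating, we see that the average of $|Y'|^2+\sum_k(Y_{k+1}-Y_k)^{-1}$ over $[0,\tau]$ tends to $0$.
\end{proof}

\subsection{Relaxation of the velocities}

\begin{prop}\label{long}
There is $\gamma_0>0$, depending only on $F$ and $N$, with the following property. For each $G\geq1$ there is $\delta_1>0$ such that, if \eqref{dec} holds at some $s_1\geq1/\delta_1$ with
\[
 \kappa\leq\gamma_0,\qquad\sqrt{s_1}\,|a|\leq G,\qquad\delta\leq\delta_1,
\]
then \eqref{dec} holds for all $s\geq s_1$. Moreover, for some $\mu=\mu(N)>0$, as $s\to\infty$
\begin{equation}\label{final}
 \|u-\Phi\|_\eps+\|u_s\|+|a'|=O\Big(\frac{\log s}{\sqrt s}\Big),\qquad|a-a^*|=O(s^{-\mu}).
\end{equation}
\end{prop}

\begin{proof}
We choose small constants in the order $d_0$, $\gamma\leq\gamma_1$, $\gamma_0$, $\delta_1$. Consider the maximal interval starting at $s_1$ on which $\kappa\leq\gamma$, $\delta\leq\gamma$ and $|a|\leq A$. There the solution is $1$-admissible. With $\tau:=s-s_1$, Theorem \ref{decay}(ii) gives
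\begin{equation}\label{dd}
 \delta\lesssim\delta_1e^{-c\tau}+\omega,
\end{equation}
so $\delta\leq\gamma/2$. We show that the other two bounds also improve.

Step 1. The effective equation. By \eqref{p},
\begin{equation}\label{q}
 q'+q=-\frac2s\nabla W(a)-\frac qs+O\Big(\frac{\delta^2+s^{-1}}{sg}\Big).
\end{equation}
Define the corrected position $\bar a:=a+q+\ell/M$. Then $|\bar a-a|\lesssim\kappa g$. Hence $\nabla W(\bar a)=\nabla W(a)+O(\kappa/g)$, and $g$ is comparable to $\min\{d,1\}$, where $d$ is the minimal gap of $\bar a$. Adding \eqref{q} and \eqref{ell} divided by $M$, we find
\begin{equation}\label{gf}
 s\,\bar a'=-2\nabla W(\bar a)+O(\varrho/g),\qquad\varrho:=\kappa+\delta^2+g\big(\omega+\delta\log s+\sqrt s\,\delta^2\big).
\end{equation}
In particular $|\bar a'|\lesssim s^{-1/2}$. Since $N\geq2$, we have $g\lesssim|\bar a|$, and so $g\sqrt s\lesssim G(1+\tau)^2$. With \eqref{dd} this gives
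\[
 \varrho\lesssim\gamma+G\delta_1+s_1^{-1/2}\log^2s_1\lesssim\gamma.
\]

Step 2. The minimal gap. Let $d=\bar a_{i+1}-\bar a_i$. In $\pt_{a_i}W-\pt_{a_{i+1}}W$ the pair itself contributes $2\coth d$. Another point at distance $X$ from the pair contributes $-(\coth X-\coth(X+d))$, which is increasing in $X$. The $n$th point on either side has $X\geq nd$, so the sum over each side is at least $-(\coth d-\coth Nd)$. The last term of \eqref{W} contributes at least $-Nd/2$. Therefore
\[
 \pt_{a_i}W-\pt_{a_{i+1}}W\geq2\coth Nd-\frac{Nd}2\geq\frac2{Nd}-\frac{Nd}2.
\]
Take $d_0\leq1/N$. For small $\gamma$, \eqref{gf} gives, for almost every $s$,
\begin{equation}\label{gap}
 s\,d'\geq\frac1{Nd}\quad\text{whenever }d\leq d_0.
\end{equation}
As $s_1$ is large, $d(s_1)\leq d_0$. So $d$ increases until it reaches $d_0$, and afterwards $d\geq d_0$. In particular $(sg^2)^{-1}\lesssim\gamma_0$. By \eqref{q} and Young's inequality,
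\begin{equation}\label{K}
 (s|q|^2)'\leq-s|q|^2+\frac C{sg^2}.
\end{equation}
Hence $\kappa\leq C\gamma_0\leq\gamma/2$.

Step 3. Boundedness and convergence. While $d\leq d_0$, \eqref{gf} and \eqref{gap} give $|\bar a'|\lesssim1/(sd)\lesssim d'$. So until $d$ reaches $d_0$ we have $|\bar a|\leq|\bar a(s_1)|+Cd_0\leq1$, by the choice of $d_0$. On $\{|a|\leq A+1\}$ we have $\nabla^2W\geq\mu_0I$ for some $\mu_0=\mu_0(N)>0$. Once $d\geq d_0$, \eqref{gf} therefore yields
\begin{equation}\label{conv}
 s\,|\bar a-a^*|'\leq-2\mu_0|\bar a-a^*|+C\varrho/d_0.
\end{equation}
For small $\gamma$ it follows that $|\bar a-a^*|\leq|a^*|+1$, and so $|a|\leq A-\frac12$. All three bounds have improved, and the maximal interval is $[s_1,\infty)$.

Since $\int^\infty\mathrm ds/s=\infty$, \eqref{gap} shows that $d$ does reach $d_0$. Then \eqref{K} gives $\kappa=O(1/s)$, and \eqref{dd} gives $\delta=O(\omega)$. By \eqref{kin} and \eqref{b}, the first estimate in \eqref{final} follows. Also $\varrho=O(s^{-1/2}\log^2s)$, so \eqref{conv} gives the second estimate with $\mu=\min\{\mu_0,1/3\}$.
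\end{proof}

We can now put the three stages together.

\begin{proof}[Proof of Theorem \ref{mainth}]
Step 1. Existence and uniqueness follow from Proposition \ref{wp}. By Lemma \ref{odelem} choose $\tau_0$ with $\kappa_0(\tau_0)\leq\gamma_0/2$. Let $\Lambda:=1+\max_{[0,\tau_0]}\kappa_0$ and $G:=1+\max_{[0,\tau_0]}|Y|$, and let $\delta_1$ be given by Proposition \ref{long}. These constants do not depend on $L$ or $\eta$.

By Proposition \ref{entry}, for small $\eta$ and large $L$ the solution is $\Lambda$-admissible at $s_0$. Consider the maximal subinterval of $[s_0,s_0+\tau_0]$, starting at $s_0$, on which it remains so and $\sqrt{s_0}\,|a|\leq G$. There $\delta\leq C\eta+o(1)$, by Theorem \ref{decay}(i). Put $\widetilde Y:=\sqrt{s_0}(a+\ell/M)$ and $P:=\sqrt{s_0}\,q$. Since $\nabla W(a)=\sqrt{s_0}\,\nabla W_0(\sqrt{s_0}\,a)+O(|a|)$, equations \eqref{ell} and \eqref{p} give
\[
 \widetilde Y'=P+O(\delta^2)+o(1),\qquad P'+P=-2\nabla W_0(\widetilde Y)+O(\delta^2)+o(1).
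\]
The gaps of $\widetilde Y$ are bounded below, because $\kappa\leq\Lambda$. By Gronwall's inequality and Proposition \ref{entry},
\[
 |\sqrt{s_0}\,a-Y|+|P-Y'|+|\kappa-\kappa_0|\leq C\eta+o(1).
\]
So for small $\eta$ and large $L$ the subinterval is all of $[s_0,s_0+\tau_0]$, and Proposition \ref{long} applies at $s_1=s_0+\tau_0$. This proves \eqref{final}.

Step 2. We return to the original variables. Define $x_j(t)$ by
\[
 t+T=e^s\cosh a_j(s),\qquad x_j=e^s\sinh a_j(s).
\]
Since $a'\to0$, this defines a $C^1$ curve for large $t$. The curves do not meet, and $s=\log t+O(1)$. We have
\[
 x_j'(t)=\frac{\tanh a_j+a_j'}{1+a_j'\tanh a_j},
\]
so (i) follows from \eqref{final}.

Let $\bar s$ correspond to $t_0$ on the $j$th curve. Near the point $(t_0,x_j(t_0),0)$, the coordinates $e^{\bar s}(s-\bar s)$ and $e^{\bar s}(\zeta-a_j(\bar s))$ converge in $C^1_{loc}$ to the Lorentz frame with velocity $v_j^*$. In these coordinates \eqref{final} shows that $u$ converges in $H^1_{loc}$ of spacetime to the steady solution $\phi+(N-j)\pi$. This is (ii).

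Finally, the point $(\rho t,\rho z)$ has $s=\log\rho+\frac12\log(t^2-|z|^2)+o(1)$, and its coordinate $\zeta$ tends to the argument of $U_{a^*}$ in (iii). Both statements hold in $C^1_{loc}$ of the cone. Away from the points $a_j^*$ we have $\Phi=U_{a(s)}\to U_{a^*}$ smoothly. So (iii) also follows from \eqref{final}.
\end{proof}

\begin{rem}
Although \eqref{PN} is reversible, \eqref{gf} is a gradient flow in the time $\log s\approx\log\log t$. The energy that the dislocations do not keep is carried off along the light cone. For $N=2$ this gives a formal check of the terminal speed, which is not used in the proof. In units of $\frac\pi2\log t$, the initial energy in $|z|<t$ is $N^2=4$. The two moving dislocations carry $2\cosh a_2^*=2+\sqrt2$. The square root singularity of $U_{a^*}$ at the light cone carries $8\beta^4/(1-\beta^4)$ with $\beta=\tanh(a_2^*/2)$, and this equals the remaining $2-\sqrt2$.
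\end{rem}

\appendix

\section{Proof of Proposition \ref{wp}}\label{appA}

We use Miyatake's estimate \cite{Miyatake} for the Neumann problem for a second order hyperbolic equation with smooth coefficients. Suppose the Cauchy data are in $H^1\times L^2$, the source is in $L^2$, and the Neumann datum is in $L^2_tH^{1/2}_x$. Then the solution lies in $C_tH^1\cap C^1_tL^2$, and on bounded time intervals its norm is controlled by these norms of the data.

Step 1. Assume first that $(u_0,u_1)\in H^1\times L^2$. Let $u^{n+1}$ solve the linear problem with these Cauchy data and Neumann datum $f(u^n)$. Since $\|f(u)\|_{H^{1/2}(\R)}\lesssim\|u\|_{H^1}$, the iterates are bounded in $C_tH^1\cap C^1_tL^2$ on bounded intervals. By even reflection, a Neumann datum $\psi$ contributes
\[
 -\frac1\pi\int_0^t\int_{|x-x'|<t-t'}\frac{\psi(t',x')}{\sqrt{(t-t')^2-(x-x')^2}}\ud x'\ud t'
\]
to the trace of the solution. With the factor $1/\pi$, the kernel has integral $1$ in $x'$. Hence the traces of $u^n$ converge in $C_tL^2_x$, and the weak limit $u$ solves \eqref{PN}. Its Neumann datum is in $L^2_tH^{1/2}_x$, so $u$ has the stated regularity. The same formula and Gronwall's inequality give uniqueness in backward light cones. Data in $H^1_{loc}\times L^2_{loc}$ are then treated by truncation. This proves (i).

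Step 2. Let $u_n$ be mollifications of $u$ in $(t,x)$. They are smooth solutions of the wave equation and converge to $u$ in $H^1_{loc}$ of spacetime. Their Dirichlet and Neumann traces converge to $u$ and $f(u)$ in $H^{1/2}_{loc}(\R^2)$. For tangential $X$, the boundary term $\int\pt_yu_n\,Xu_n$ therefore converges to the pairing of $f(u)\in H^{1/2}_{loc}$ with $Xu\in H^{-1/2}$. This pairing equals $-\int F(u)\operatorname{div}_{t,x}X$, as one sees by passing to the limit in the same formula for $u_n$. The bulk terms converge in $L^1$, which proves (iii). For (ii), apply the linear estimate with time function $t-k(z)$ to localized differences $u_n-u_{n'}$. It shows that the Cauchy data of $u_n$ on $t=k(z)$ converge, uniformly over compact families of surfaces. \qed

\section{Proof of Lemma \ref{far}}\label{appB}

By elliptic regularity $\phi$ has bounded derivatives of all orders. Let $\psi:=\phi_x(\cdot,0)$ and $n:=(1-V)\psi$, where $V=f'(\phi(\cdot,0))$. By \eqref{layer}, $n=O(|x|^{-3})$. Differentiating the boundary condition gives $(1+(-\pt_{xx})^{1/2})\psi=n$. Thus $\int n=\int\psi=-\pi$ and
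\[
 \psi=\mathcal K*n,\qquad\mathcal K(x):=\frac1\pi\int_0^\infty\frac{ye^{-y}}{x^2+y^2}\ud y.
\]
The kernel is integrable, and at infinity $\mathcal K=(\pi x^2)^{-1}+O(x^{-4})$ and $\mathcal K'=O(|x|^{-3})$. Splitting the convolution at $|x'|=|x|/2$, we see that it preserves the bounds $O(|x|^{-1})$ and $O(|x|^{-2})$. In the same way, for bounded $\tilde n=O(|x|^{-3})$,
\[
 \mathcal K*\tilde n=\frac1{\pi x^2}\int\tilde n+O(|x|^{-3}).
\]
Hence $\psi=-x^{-2}+O(|x|^{-3})$. Next, $\psi'=\mathcal K*n'$, where $n'=(1-V)\psi'-f''(\phi)\psi^2$ has integral zero. Starting from $\psi'=O(1)$, three iterations give $\psi'=O(|x|^{-3})$.

The function $\Psi:=\phi_y+i\phi_x$ is holomorphic and bounded, and so is $\Psi'$. On the real line, $\Psi=f(\phi)+i\psi=x^{-1}+O(x^{-2})$ and $\Psi'=V\psi+i\psi'=-x^{-2}+O(|x|^{-3})$. By the Phragm\'en--Lindel\"of principle, the functions
\[
 (z+i)^2\big(\Psi-(z+i)^{-1}\big)\qquad\text{and}\qquad(z+i)^3\big(\Psi'+(z+i)^{-2}\big)
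\]
are bounded in the half plane. Since $\theta_y+i\theta_x=1/z$, this proves the cases $k=1,2$. The case $k=0$ follows by integrating along half circles from the real line, where $\phi-\theta=O(1/|x|)$. \qed

\end{document}
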